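\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb}
\newcommand{\CC}{\mathbb{C}}\newcommand{\PP}{\mathbb{P}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ay}{\mathcal{A}}\newcommand{\Oh}{\mathcal{O}}\newcommand{\De}{\mathcal{D}}
\newcommand{\Ge}{\mathcal{G}}\newcommand{\Ue}{\mathcal{U}}\newcommand{\Ve}{\mathcal{V}}
\newcommand{\Sig}{\Sigma}\newcommand{\eps}{\varepsilon}\newcommand{\dir}{\vartheta}
\newcommand{\fl}{\mathfrak{l}}\newcommand{\fn}{\mathfrak{n}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Span}[1]{\langle#1\rangle}\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\sgn}{sgn}
\newtheorem{thm}{Theorem}[section]\newtheorem{prop}[thm]{Proposition}
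\newtheorem{cor}[thm]{Corollary}\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}\newtheorem{dfn}[thm]{Definition}
\newenvironment{pf}{\paragraph{Proof}}{\hfill$\square$\par\medskip}

\title{Admissible subcategories of quartic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We classify the admissible subcategories of the derived category of every smooth complex quartic threefold. Apart from zero and the whole category, they are the subcategories generated by one line bundle, and their orthogonals. In particular, a quartic threefold contains no phantom or quasiphantom, and its exceptional objects are the shifts of line bundles. The proof follows an autoequivalence along a pencil of K3 surfaces, and uses the positivity of an automorphic Green function.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

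Several surfaces of general type with $p_g=0$ carry an exceptional collection which has maximal length but is not full \cite{BBS,AO,BBKS}. Coughlan \cite{Cou} enumerated such collections on many abelian covers of del Pezzo surfaces. The orthogonal complement is a \emph{quasiphantom}: a nonzero admissible subcategory with zero Hochschild homology and torsion Grothendieck group. It is a \emph{phantom} if the Grothendieck group vanishes \cite{GO,BBKS}.

These surfaces imitate del Pezzo surfaces numerically, so one asks whether the same phenomenon occurs on Fano varieties themselves. Pirozhkov \cite{Pi} excluded phantoms on del Pezzo surfaces and classified the admissible subcategories of $\PP^2$; see \cite{BK} for further rational surfaces. On the other hand, Krah \cite{Kr} found a phantom on a rational surface, and blowing up $\PP^4$ along that surface gives a Fano fourfold with a phantom. The question for Fano threefolds is Problem 21 of \cite{JS}. For quartic threefolds we answer it by a complete classification.

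\begin{thm}\label{thm!main}
Let $X\subset\PP^4_\CC$ be a smooth quartic threefold. The admissible subcategories of $D^b(X)$ are $0$, $D^b(X)$, $\Span{\Oh_X(k)}$ and $\Oh_X(k)^\perp$, where $k\in\ZZ$.
\end{thm}

\begin{cor}
The category $D^b(X)$ contains no phantom and no quasiphantom. Every exceptional object is a shift of a line bundle. Up to tensoring with a line bundle and mutation, $\Span{\Oh_X^\perp,\Oh_X}$ is the only nontrivial semiorthogonal decomposition.
\end{cor}

We start from Pirozhkov's idea. By a theorem of Addington \cite{Add}, an admissible subcategory $\Ay$ induces an autoequivalence $T_\Ay$ of each anticanonical divisor. On an elliptic curve, $T_\Ay$ is essentially determined by its action on cohomology. On a K3 surface of Picard rank one, the cohomologically trivial autoequivalences contain a free group of infinite rank \cite{BB}. Nordskova and Van den Bergh \cite{NV} used this structure to study full exceptional collections on Fano threefolds. For a phantom, however, $T_\Ay$ could a priori be any cohomologically trivial element.

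We therefore move the K3 surface in a pencil. For two base points $x,y$, the stalks at $y$ of $T_\Ay(\Oh_x)$ form trivial bundles on $\PP^1$, because they come from $X$. The autoequivalence also determines a geodesic in a branched cover of the hyperbolic plane. The central step relates these two facts.

\begin{thm}[Theorem \ref{thm!straight}]
If the stalk bundles are trivial, then the geodesic has no bends: it projects isometrically onto a line in the hyperbolic plane.
\end{thm}

Section \ref{sec!prelim} recalls the twist $T_\Ay$ and stability conditions on quartic surfaces. Section \ref{sec!families} controls the special members of the pencil, which are nodal or have larger Picard group. In Section \ref{sec!degrees} we express degrees of bundles on the pencil through a Green function. Section \ref{sec!straight} proves the straightness theorem, and Section \ref{sec!proof} deduces Theorem \ref{thm!main}. Appendix \ref{app} contains an estimate in hyperbolic geometry.

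\begin{rmk}\rm
We work over $\CC$, and no computer calculation is needed. Section \ref{sec!families} and Appendix \ref{app} use properties special to quartics, so we make no claim about other Fano threefolds.
\end{rmk}

\section{Preliminaries}\label{sec!prelim}

\subsection{The twist of an admissible subcategory}

Let $H=-K_X$ be the hyperplane class, $\Pi=|H|$, and $\Ue\to\Pi$ the universal hyperplane section. For any base change $\pi$ of this family, write $\uHom=R\pi_*R\mathcal{H}om$.

Let $\Ay\subset D^b(X)$ be admissible, and let $\pr$ be the right adjoint of its inclusion. Each $x\in X$ gives a triangle
\[A_x\to\Oh_x\to B_x,\qquad A_x=\pr\Oh_x\in\Ay,\quad B_x\in\Ay^\perp.\]
Restriction from $X\times\Pi$ to $\Ue$ is a spherical functor. Its cotwist is the Serre functor, up to a shift and a line bundle from $\Pi$. By \cite{Add,HLS}, it remains spherical on $\Ay\boxtimes D^b(\Pi)$. Its twist is a $\Pi$-linear autoequivalence $T_\Ay$, which acts on perfect complexes on every base change and preserves $\uHom$. On a fibre $i\colon\Sig\to X$ there is a triangle
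\begin{equation}\label{eqn!twist}
i^*\pr i_*\to\mathrm{id}\to T_\Ay.
\end{equation}
Write $T$ for the spherical twist in $\Oh$, and $L$ for tensoring with $\Oh(H)$. A \emph{word} is a composite of $T^{\pm1}$ and $L^{\pm1}$.

\subsection{Quartic surfaces of Picard rank one}

Let $\Sig$ be a smooth quartic with $\Pic\Sig=\ZZ H$, for example a very general member of $\Pi$. An object $E$ of rank $r$ with $c_1=dH$ has Mukai vector $v(E)=(r,d,\chi(E)-r)\in\Lambda=\ZZ^3$. The Euler form is
\[\chi\big((r,d,s),(r',d',s')\big)=rs'+r's-4dd'.\]
We identify the upper half plane $\HH$ with the positive sheet of $\chi(p,p)=2$, by sending $\tau=\beta+i\gamma$ to $(1,\beta,2|\tau|^2)/(\sqrt2\gamma)$. Then $\chi(p,p')=2\cosh d(p,p')$. We call the integral points \emph{holes}.

Put $o=v(\Oh)=(1,0,1)$ and $n=v(\Oh_x)=(0,0,1)$. The functors $L$ and $T$ act by $\tau+1$ and $-1/(2\tau)$. These maps generate a triangle group $\Gamma$ of type $(2,4,\infty)$, and the holes form the orbit $\Gamma o$. Thus $\Gamma$ contains the half turn about each hole.

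We use the following results of Bridgeland \cite{Br} and Bayer--Bridgeland \cite{BB}.
\begin{enumerate}
\item[(S1)] The main component of the space of stability conditions, modulo $\widetilde{\mathrm{GL}}{}_2^+(\RR)$, is the universal cover $\widetilde\HH$ of the complement of the holes. The central charge over $p$ is the projection $\Lambda_\RR\to p^\perp=T_p\HH$. The vertical rays from $\infty$ which meet no hole lift to a sheet of tilted stability conditions, in which all $\Oh_x$ are stable of the same phase.
\item[(S2)] All autoequivalences preserve this component, and modulo shifts they form the group of lifts of $\Gamma$. Hence each is a word up to shift. The twist $T$ rotates anticlockwise through $\pi$ about a puncture over $o$, and $(TL)^4$ is a shift (see also \cite{CK}).
\end{enumerate}

The metric completion $\widehat\HH$ of $\widetilde\HH$ has branch points of infinite angle over the holes. It is complete, simply connected and locally CAT$(-1)$, hence CAT$(-1)$. Its \emph{vertices} are the branch points $w(o)$ and the cusps $w(\infty)$, for words $w$. The \emph{objects at} these vertices are the shifts of $w(\Oh)$ and $w(\Oh_x)$ respectively.

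A \emph{segment} is a geodesic with no vertex in its interior, and its ends are \emph{visible} from one another. The directions at a vertex form a real line, which we order anticlockwise. At $\infty$ this is the order given by $\beta$.

For a chain of segments, the \emph{angle} at an intermediate vertex is the direction of the next vertex minus the direction of the previous one. The chain is a geodesic if and only if each angle is at least $\pi$ (a \emph{left turn}) or at most $-\pi$ (a \emph{right turn}). Any two vertices are joined by a unique geodesic, and it is a finite chain. We measure lengths outside a $\Gamma$-invariant family of small horoballs. The lengths of chains between vertices then form a closed discrete set.

\begin{lemma}\label{lem!stab}
Let $B$ be an object at a vertex $b$.
\begin{enumerate}
\item[(1)] $B$ is stable at every point visible from $b$.
\item[(2)] If $A$ is an object at a vertex visible from $b$, then $\Hom^*(A,B)$ lies in a single degree. This degree is $1$ exactly when $A$ and $B$ have the same phase along the segment.
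\item[(3)] For any object $C$, the condition $\phi^+(C)\le\phi(B)$ at a point visible from $b$ depends only on the direction $\dir$ of that point. Denote it by $C\preceq_\dir B$. It implies $C\preceq_{\dir'}B$ for all $\dir'>\dir$.
\end{enumerate}
\end{lemma}

\begin{pf}
Along a segment, take the imaginary part of the central charge $Z$ to be the normal component. It is constant, so the categories $\mathcal{P}(\le1)$ and $\mathcal{P}(1)$ are constant, as are the simple objects of $\mathcal{P}(1)$. This gives the first claim of (3). We may assume that $b$ is $\infty$ or $o$. At $\infty$, both (1) and (3) follow from the construction by tilting.

At $o$, the bundle $\Oh$ is stable in the vertical direction, and the set of stable directions is open. In a limiting direction, the stable factors of $\Oh$ are constant along the segment, and their central charges are positive multiples of $Z(\Oh)$. These tend to zero at $o$, so the factors have classes in $\ZZ o$. Hence $\Oh$ is stable, which proves (1). Part (2) follows by Serre duality.

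The condition in (3) is closed in $\dir$, so it suffices to increase $\dir$ slightly. Let $D$ be a stable factor of $C$ with the same phase as $\Oh$. Write $v(D)=\lambda o+\lambda'e$, where $e$ is tangent at $o$ in direction $\dir$. Since $Z(D)$ points towards $o$ along the whole segment, $\lambda'\le0$. After a small anticlockwise rotation of the segment, $D$ is still stable, and $\lambda'\le0$ says that its phase is at most that of $\Oh$.
\end{pf}

\section{Spherical objects on hyperplane sections}\label{sec!families}

\subsection{Nodal quartics}

Call a quartic surface \emph{mild} if it is locally factorial and has at most nodes. Sheaves on it have Mukai vectors in the even lattice $\ZZ\oplus\Pic\oplus\ZZ$, whose form we still denote by $\chi$. Spherical objects are required to be perfect, and stability of sheaves means Gieseker--Simpson stability.

For $D\in\Pic$, put $q(D)=(HD)^2-4D^2$. Then $q(D)\equiv0,1,4\pmod8$. If $D\notin\ZZ H$, then $q(D)\ge8$, because the resolution has no isotropic class of degree $1$ or $2$ \cite{SD}.

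We use Tate cohomology \cite{Bu}. For $F,F'\in D^b(\Sig)$ there is a triangle
\begin{equation}\label{eqn!tate}
R\Hom(F',F)^*[-2]\to R\Hom(F,F')\to\widehat{R\Hom}(F,F'),
\end{equation}
whose last term is computed in the singularity category. This category embeds fully in the sum of the categories of matrix factorisations of the nodes \cite{Or}. At a node $p$, every object is a sum of copies of one object $M$, with $M[1]\cong M$ and $\Hom(M,M)=\CC$. If $F$ gives $u_p$ copies, then each $\widehat{\Ext}{}^j(F,F)$ has dimension $u=\sum u_p^2$. Each $u_p$ is even, since $c_1(F)$ is Cartier.

\begin{lemma}\label{lem!nodal}
Let $F$ be a sheaf on a mild quartic, with Mukai vector $v$. If $F$ is simple and $\chi(v,v)>0$, then $F$ is spherical. If $F$ is not perfect and $\chi(v,v)\le0$, then $\ext^1(F,F)>\hom(F,F)$.
\end{lemma}

\begin{pf}
For large odd $N$, consider $\chi(v(F),v(F'))-\sum_{j\le N}(-1)^j\ext^j(F,F')$. It vanishes if either object is perfect, and is additive on triangles with a perfect term. So it depends only on the images in the singularity category. The skyscraper at a node has $u_p=2$ and Betti numbers $1,3,4,4,\dots$. Comparing $F$ with a sum of skyscrapers gives
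\[\chi(v,v)=\hom(F,F)-\ext^1(F,F)+\ext^2(F,F)-u/2.\]
By \eqref{eqn!tate}, $\ext^2\ge u$, which proves the second claim. For simple $F$, it also gives $\ext^2\le u+1$ and $\ext^1\ge u-1$. Thus $2\le\chi(v,v)\le3-u/2$. As $4$ divides $u$, we get $u=0$, and the first claim follows.
\end{pf}

Filter a complex first by its cohomology sheaves and then by their Harder--Narasimhan filtrations; we call the result its HN filtration. A \emph{spherical filtration} is a refinement of it with two properties. Its factors $F_j$ are shifted direct sums of semistable spherical sheaves, with the reduced Hilbert polynomials of the corresponding HN factors, and
\begin{equation}\label{eqn!order}
\Hom^{\le0}(F_j,F_k)=0\quad\text{for }j<k.
\end{equation}
The next statement extends Mukai's lemma \cite{Mu,BB} to nodal surfaces.

\begin{lemma}\label{lem!mukai}
A spherical complex $G$ on a mild quartic has a spherical filtration. On a smooth quartic, the factors of any filtration of $G$ satisfying \eqref{eqn!order} are rigid.
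\end{lemma}

\begin{pf}
Take a filtration satisfying \eqref{eqn!order}. Let $\fp$ be the complex of filtered endomorphisms, $\fl=\bigoplus R\Hom(F_j,F_j)$, and $\fn$ the fibre of $\fp\to\fl$. By \eqref{eqn!order}, $H^1\fp\subset\Ext^1(G,G)=0$. So $H^0\fl\to H^1\fn$ is surjective and $H^1\fl\to H^2\fn$ is injective.

Let $\hat\fn$ be the Tate version of $\fn$. By \eqref{eqn!tate} and \eqref{eqn!order}, $H^1\fn\to H^1\hat\fn$ is surjective and $H^2\fn\cong H^2\hat\fn$. The complex $\hat\fn$ is $2$-periodic, and is built from complexes whose even and odd cohomology have equal dimensions. Therefore
\begin{equation}\label{eqn!mukai}
\sum_j\ext^1(F_j,F_j)\le\dim H^2\hat\fn=\dim H^1\hat\fn\le\sum_{F_j\text{ not perfect}}\hom(F_j,F_j).
\end{equation}
This proves the claim about smooth quartics.

In general, refine each HN factor using the slope defined by an injective homomorphism $\Pic\to\RR$. The stable factors of each $F_j$ then have proportional Mukai vectors. If $v(F_j)$ has positive square, these stable factors are spherical by Lemma \ref{lem!nodal}. They are isomorphic because they pair positively, so $F_j$ is a shifted sum of copies of one spherical sheaf. Any other $F_j$ contributes strictly more to the left side of \eqref{eqn!mukai} than to the right, so it cannot occur.
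\end{pf}

\begin{lemma}\label{lem!bundle}
Let $F$ be a semistable sheaf on a mild quartic, with $v=v(F)\in\Lambda$ and $\chi(v,v)>0$. Then $F$ is a sum of copies of a stable spherical vector bundle $S$ with $v(S)\in\Lambda$.
\end{lemma}

\begin{pf}
A stable factor $S$ has Mukai vector $cv+\delta$ with $c>0$ and $\delta\perp\Lambda$. Its square is $c^2\chi(v,v)+q(c_1S)/4>0$. So $S$ is spherical and $q(c_1S)<8$, whence $\delta=0$. As before, $F$ is a sum of copies of $S$. Write $v(S)=(r,d,s)$. From $rs-2d^2=1$ we get $\gcd(r,4d)=1$, so $S$ is slope stable. Then $S^{\vee\vee}$ is simple, and its Mukai vector has square $2+2r\,\mathrm{length}(S^{\vee\vee}/S)$. By Lemma \ref{lem!nodal}, $S$ is reflexive. Being perfect, it is locally free.
\end{pf}

Let $\Ge$ be a perfect complex on $\Ue$ which is spherical on every fibre. A geometric point $t$ of $\Pi$ is \emph{good} if $\Sig_t$ is mild and the HN factors of $\Ge_t$ have Mukai vectors in $\Lambda$ of positive square.

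\begin{lemma}\label{lem!deform}
Suppose that $\Sig_t$ is mild.
\begin{enumerate}
\item[(1)] If $t$ is good, then the cohomology sheaves of $\Ge$ are locally free near $\Sig_t$, and every generisation of $t$ with smooth fibre is good.
\item[(2)] Suppose that the determinants of the spherical sheaves in a spherical filtration of $\Ge_t$ extend over an integral formal germ $Z$ through $t$. If the generic point of $Z$ is good, then so is $t$.
\end{enumerate}
\end{lemma}

\begin{pf}
In (2), each spherical sheaf extends over $Z$, since the trace identifies its obstruction with that of its determinant. By \eqref{eqn!order} and Serre duality, $\Ext^{\ge2}(F_k,F_j)=0$ for $j<k$, so the gluing classes also extend. The resulting deformation is $\Ge$, because $\Ge_t$ is rigid. Thus the HN factors at $t$ deform to the generic HN factors, proving (2). For (1), use Lemma \ref{lem!bundle} and apply the same argument over the full germ of $\Pi$.
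\end{pf}

\subsection{Noether--Lefschetz divisors}

\emph{Until the end of Section \ref{sec!straight}, the equation of $X$ has algebraically independent coefficients.}

Let $Z$ be an irreducible $\mathrm{GL}_4$-invariant locus of quartic surfaces, defined over $\overline\QQ$. The pairs consisting of a quartic threefold and a hyperplane section in $Z$ form an irreducible variety. Hence the locus $Z_X\subset\Pi$ of such sections is either empty or has the same codimension as $Z$. Its components are Galois conjugate, and their generic points are generic in $Z$.

Smooth quartics of Picard rank $1+k$ form countably many loci of codimension $k$. Those with a primitive sublattice $\Span{H,D}$ with $q(D)=q$ form an irreducible divisor \cite{Do}, whose closure we call $\De_q$. Here $q=9,12,16,17,20,\dots$. The divisors $\De_9$ and $\De_{12}$ correspond to lines and conics. We also use two classical facts: the families of lines and of conics on $X$ are irreducible \cite{Col,CMW}, and a general line meets $81$ others \cite{Te}.

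\begin{prop}\label{prop!codim}
The cohomology sheaves of $\Ge$ are locally free over the complement of a subset of codimension at least two in $\Pi$.
\end{prop}

\begin{pf}
We show that all points of codimension one are good. A mild fibre with Picard group $\ZZ H$ is good by Lemma \ref{lem!mukai}. This includes the generic nodal section. It remains to treat the components of $(\De_q)_X$.

\emph{The case $q=12$.} The generic fibre contains two conics, with sum $H$. The Galois group exchanges them, since the family of conics is irreducible. The HN factors are Galois invariant and rigid, so the point is good.

\emph{The case $q=9$.} The components of the curve of ordered pairs $(\ell,\ell')$ of incident lines are conjugate. So they have equal degrees and multiplicities over the curve of lines, and their number divides $81$. Hence one of them is preserved by exchanging $\ell$ and $\ell'$. This gives a point $t$ of codimension two, whose fibre is smooth with $\Pic_\QQ=\Span{H,\ell,\ell'}_\QQ$, and whose Galois group exchanges the lines.

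Refine the HN filtration of $\Ge_t$ using a general Galois invariant homomorphism $\Pic\to\RR$. Each factor is a shift of a rigid sheaf $F$ with invariant Mukai vector $v$. A stable factor of $F$ has class $cv+\frac j2(\ell-\ell')$ with $j\in\ZZ$, and
\[c^2\chi(v,v)+\tfrac32j^2=2.\]
A factor with $j=0$ pairs positively with all the others, and then $F$ is a sum of copies of it. Otherwise there are two stable factors $S_\pm$, occurring equally often, with $\ext^1(S_+,S_-)=1$. The two nonsplit extensions $P_\pm$ between them are spherical, and $\Ext^1(P_\pm,S_+\oplus S_-)=0$ by Serre duality. So $F$ is a direct sum of copies of $P_\pm$ and $S_\pm$. Rigidity and invariance of $v$ exclude the summands $S_\pm$.

We thus have a spherical filtration whose determinants extend wherever the conic class $\ell+\ell'$ does. By the previous case and Lemma \ref{lem!deform}, $t$ is good. So is the generic point of the irreducible divisor $(\De_9)_X$.

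\emph{The cases $q\ge16$.} By surjectivity of the period map and \cite{SD}, the following Picard lattices of the resolution define irreducible loci $Z$ of codimension two, whose generic member is a mild quartic:
\begin{align*}
q=16&\colon\quad\Span{H}\oplus\Span{C_1}\oplus\Span{C_2},\\
q\ge17&\colon\quad\Span{H,\eta}\oplus\Span{C_1},\qquad q(\eta)=q-8.
\end{align*}
The $C_j$ are the exceptional curves. The class $C_1+C_2$, respectively $\eta+C_1$, shows that $Z\subset\De_q$.

We check that $Z_X$ is nonempty. At a general $f\in Z$ with a node $p$, the conormal space of $Z$ has a basis consisting of evaluation at $p$ and a second functional $\lambda$. Choose a general cubic $c$. Then $c(p)\ne0$, and $\lambda(lc)\ne0$ for some linear form $l$ vanishing at $p$. The hyperplane sections of $f+x_4c+\cdots=0$ deform $f$ by the linear multiples of $c$, so they meet $Z$ transversally. This persists for nearby threefolds.

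By conjugacy, every component of $(\De_q)_X$ contains a generic point $t$ of $Z_X$. For $q=16$, we have $\Pic\Sig_t=\ZZ H$, so $t$ is good. For $q\ge17$, we have $\Pic\Sig_t=\Span{H,\eta}$, which extends along a branch of $(\De_{q-8})_X$. So $t$ is good by induction and Lemmas \ref{lem!mukai} and \ref{lem!deform}(2). Lemma \ref{lem!deform}(1) finishes the proof.
\end{pf}

\subsection{Families on a pencil}

Fix $\Ay$ and a very general pencil $\pi\colon\Ve\to\PP^1$ in $\Pi$. The map $\varphi\colon\Ve\to X$ blows up the base curve, and a base point $x$ gives a section $\ell_x$. Let $\Psi$ belong to the countable group generated by $T$, $L$, $T_\Ay$ and shifts. By Proposition \ref{prop!codim}, \emph{the cohomology sheaves of $\Psi(\Oh_\Ve)$ are locally free}.

Fix a base point $x$. A \emph{family at} the vertex $w(o)$ or $w(\infty)$ is a shift of $w(\Oh_\Ve)\otimes\pi^*M$ or $w(\Oh_{\ell_x})\otimes\pi^*M$, where $M\ne0$ is a vector bundle. We also count $R=\Oh_{\ell_y}$, for another base point $y$, as a family at $\infty$.

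\begin{cor}\label{cor!families}
\begin{enumerate}
\item[(1)] If $A$ and $B$ are families at the ends of a segment, then $\uHom(A,B)$ is a shifted vector bundle.
\item[(2)] If $\Psi$ is the identity on very general fibres, then it preserves $\Oh_{\ell_x}$ and each $\Oh(kH)$, up to line bundles from $\PP^1$.
\end{enumerate}
\end{cor}

\begin{pf}
(1) By Lemma \ref{lem!stab}, it suffices to show that no extra degree appears on a special fibre. We may apply a word to both families, or exchange them using Serre duality. If $A=\Oh_{\ell_y}$ and $B$ is at a branch point, the claim follows from local freeness.

Suppose that $A=\Oh$ and $B$ is at a branch point. For $k\gg0$, the highest cohomology sheaf of $T^kB_t$ lies in degree $k-2+\max\{j:H^j(B_t)\ne0\}$. So this maximum is independent of $t$. Using $T^{-k}$, so is the minimum.

Finally, suppose that $A=\Oh_{\ell_y}$ and $B=w(\Oh_{\ell_x})$. The dimensions of $H^j(B_t(k))$ are independent of $t$, because $w^{-1}\Oh(-kH)$ has locally free cohomology. The general $B_t$ is a shifted vector bundle. Taking $k\gg0$ and $k\ll0$, every $B_t$ is the same shift of a maximal Cohen--Macaulay sheaf. This sheaf is locally free at the smooth point $y$.

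(2) The object $\Psi(\Oh(kH))$ is a line bundle, and the fibres are integral, so the claim holds for it. Hence on each fibre, $H^*(\Psi(\Oh_x)(k))=\CC$ for all $k$, and $\Psi(\Oh_x)$ is a skyscraper. So $\Psi(\Oh_{\ell_x})$ is a line bundle on a section, which must be $\ell_x$.
\end{pf}

\section{Degrees along the pencil}\label{sec!degrees}

\subsection{A symplectic form}

Since $\omega_\pi=\pi^*\Oh(1)$, duality gives $\uHom(F,E)=\uHom(E,F)^\vee(-1)[-2]$. Write $\chi(E,F)$ for the rank of $\uHom(E,F)$. Then
\[\omega(E,F)=\deg\uHom(E,F)+\tfrac12\chi(E,F),\qquad m(E,F)=\omega(E,F)/\chi(E,F)\]
are skew-symmetric. The number $m(E,F)$ is unchanged by shifts. Tensoring $F$ with $\pi^*M$ adds the slope of $M$ to it.

The real numerical Grothendieck group $K$ of $\Ve$ fits into an exact sequence
\[0\to\Lambda_\RR\xrightarrow{\iota}K\xrightarrow{v}\Lambda_\RR\to0,\qquad\iota v(E)=[E\otimes\pi^*\Oh(1)]-[E].\]
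We have $\omega(E,\iota u)=\chi(v(E),u)$, so $\omega$ is symplectic.

Put $v_k=(1,k,2k^2+1)$ and $h_k=(0,1,4k)$. Riemann--Roch on $X$ gives $\omega(\Oh,\Oh(kH))=\frac23k^3+\frac73k$. It follows that the classes
\begin{equation}\label{eqn!sigma}
\sigma_\infty(v_k)=[\Oh(kH)]-\iota\big(\tfrac k3v_k+\tfrac5{24}h_k\big)
\end{equation}
are mutually orthogonal. So they define a Lagrangian splitting $\sigma_\infty\colon\Lambda_\RR\to K$. Since $\omega(\Oh(kH),\Oh_{\ell_x})=\frac12$, we get
\begin{equation}\label{eqn!cusp}
[\Oh_{\ell_x}]=\sigma_\infty(n)+\iota\big(\tfrac12n-\tfrac1{12}h_0\big).
\end{equation}
Also $\omega(\sigma_\infty h_\mu,\Oh(kH))=\frac43k(\mu-k)-\frac56$. Let $A\in D^b(X)$ have rank $\rho\ne0$ and $c_1=\rho\mu H$. Line bundles span the numerical Grothendieck group of $X$ over $\QQ$, so by linearity
\begin{equation}\label{eqn!pullback}
\omega(\sigma_\infty h_\mu,\varphi^*A)=-\frac{\chi(\varphi^*A,\varphi^*A)}{3\rho}-\frac\rho6.
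\end{equation}

\subsection{The Green function}

Let $g_z$ be the radial solution of $(\Delta-6)g_z=-\delta_z$ on $\HH$ which decays at infinity. It is positive. At distance $t$ from $z$, it is $-\frac1{2\pi}\log t+O(1)$ for small $t$ and $O(e^{-3t})$ for large $t$. Summing over the holes gives a $\Gamma$-invariant function
\[g=\sum_zg_z>0.\]
This is a higher Green function in the sense of \cite{GZ}. Near the cusp it equals a multiple of $\gamma^{-2}$, up to exponentially small terms.

Write $p\otimes p$ for the operator $\chi(p,\cdot)p$. The traceless self-adjoint operator $P(p)=p\otimes p-\frac23$ satisfies $\Delta P=6P$. Therefore
\[\theta=P\,{*dg}-g\,{*dP}\]
is a closed equivariant form away from the holes. Its integral anticlockwise around a hole $z$ is $-P(z)$. Its integrals towards a cusp converge, and do not depend on the ray.

\begin{prop}\label{prop!sigma}
For a suitable $\lambda\in\RR$, the Lagrangian splittings
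\[\sigma(p)=\sigma_\infty+\iota\Big(\lambda\,n\otimes n+\int_\infty^p\theta\Big),\qquad p\in\widetilde\HH,\]
are equivariant for all words, modulo $\RR\iota$. If $B$ is a family at a branch point $b$ and $\sigma_b$ is a radial limit of $\sigma$ there, then $[B]\equiv\sigma_b(v(B))$ modulo $\RR\iota v(B)$.
\end{prop}

\begin{pf}
Lagrangian splittings modulo $\RR\iota$ form an affine space over the traceless self-adjoint operators. By \eqref{eqn!sigma}, $\sigma$ is $L$-equivariant for every $\lambda$. The failure of $T$-equivariance is a constant operator $c$.

We have $T^2[E]=[E]-\chi(o,v(E))\iota o$, which agrees with the period of $\theta$. Hence $(1+T)c=0$, which confines $c$ to a plane. By Corollary \ref{cor!families}(2) and invariance of $\omega$, the word $(TL)^4$ twists all $\Oh(kH)$ by the same line bundle from $\PP^1$. So it acts trivially on our affine space. Hence $c$ is orthogonal to $P(p_4)$, where $p_4$ is the fixed point of $TL$. As $Tp_4\ne p_4$, this confines $c$ to a line. Changing $\lambda$ changes $c$ by a multiple of $(T-1)(n\otimes n)\ne0$. We can therefore arrange $c=0$.

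For the last claim, take $B=\Oh$ and write $[\Oh]-\sigma_o(o)=\iota u$. Both terms on the left are negated by $T$ modulo $\RR\iota o$. Since $T$ acts on $\Lambda$ as the reflection in $o$, we get $u\in\RR o$.
\end{pf}

\subsection{Pseudo-triangles}

\begin{dfn}[cf.~\cite{PV}]\rm
A \emph{pseudo-triangle} is a simple closed chain of segments in $\widehat\HH$ with exactly three interior angles less than $\pi$. These three vertices are its \emph{corners}. A cusp has angle zero.
\end{dfn}

Rounding off the vertices of a simple closed chain gives a Jordan curve in the plane $\widetilde\HH$. So the chain bounds a disc $\Omega$ with no branch point in its interior.

\begin{prop}\label{prop!holonomy}
Let $B_1,\dots,B_{N+3}$ be families at the vertices of a pseudo-triangle, in anticlockwise cyclic order. Then
\[\sum_jm(B_j,B_{j+1})>\frac{N-1}2.\]
\end{prop}

\begin{pf}
The sum does not depend on the choice of families. Consider an edge from $a$ to $b$ of length $l$, and a point $p$ on it at distances $t,t'$ from its ends. Let $\sigma_a,\sigma_b$ be the limits of $\sigma$ along the edge. Then
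\[m(\sigma_a(a),\sigma_b(b))=\int_a^b\Big(\frac{\chi(a,p)\chi(p,b)}{\chi(a,b)}-\frac23\Big){*dg}=\int_a^b\Big(\frac13+\frac{e^{-2t}+e^{-2t'}}{1+e^{-2l}}\Big){*dg},\]
since the first bracket has zero normal derivative. This includes infinite edges.

At a hole $b$, put $J_b(\dir)=\int_0^\infty e^{-2t}\,{*dg}$, integrated along the full ray in $\HH$ with direction $\dir$. The half turns about the holes preserve $*dg$. So $J_b$ has period $\pi$. Unfolding an edge by the half turns about its ends shows that the exponential part of the integral is $J_a(\overrightarrow{ab})-J_b(\overrightarrow{ba})$. A cusp gives no such term.

Let $\alpha_b$ be the interior angle at a branch point $b$, and $\dir_b$ the outgoing direction. By Stokes' theorem, the terms $\frac13{*dg}$ add up to $2\int_\Omega g-\frac13\sum\alpha_b/2\pi$. The two limits of $\sigma$ at $b$ differ by $\iota P(b)\alpha_b/2\pi$, which contributes $\frac43\alpha_b/2\pi$. By \eqref{eqn!cusp}, a corner at $\infty$ contributes one third of the width of its vertical strip, which is positive. The same holds at other cusps by equivariance. Hence
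\[\sum_jm(B_j,B_{j+1})\ge\sum_b\Big(\frac{\alpha_b}{2\pi}+J_b(\dir_b)-J_b(\dir_b+\eps_b)\Big),\]
where $\eps_b=\alpha_b$ at a corner and $\eps_b=\alpha_b-\pi$ otherwise. By Gauss--Bonnet, $\sum\eps_b<\pi$.

The radial function $e^{-2t}$ centred at $b$ satisfies $(6-\Delta)e^{-2t}>0$. Apply Green's identity to it and each $g_z$ with $z\ne b$, on the infinite sector $[\dir_b,\dir_b+\eps_b]$. The function $g_b$ contributes nothing to $J_b$. We obtain
\[J_b(\dir_b)-J_b(\dir_b+\eps_b)\ge-E_b,\qquad E_b=\sum_ze^{-2d(b,z)}.\]
The sum is over the holes $z\ne b$ in the sector, with weight $\frac12$ on its boundary, and $E_b=0$ if $\eps_b=0$. Now $\sum\alpha_b=N\pi+\sum\eps_b$, and Lemma \ref{lem!estimate} gives $\sum E_b<\frac12+\sum\eps_b/2\pi$.
\end{pf}

\section{Straightness of the geodesic}\label{sec!straight}

\begin{thm}\label{thm!straight}
Let $G$ be a family at a cusp other than $\infty$, and let $c\in\ZZ$. Suppose that for general $y$, all cohomology sheaves of $\uHom(R,G)$ are sums of copies of $\Oh_{\PP^1}(c)$. Then the geodesic from this cusp to $\infty$ is either a segment, or has a single turn, of angle $\pm\pi$.
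\end{thm}

We will use the turns to construct a subbundle or a quotient bundle of impossible slope. Phases are measured on one fixed very general fibre.

Derived duality conjugates $T$ and $L$ to their inverses. So it preserves families, acts on $\widehat\HH$ by a reflection, and changes the sign of $m$.

For families $F$ and $E$, let $b_0,\dots,b_N$ be the geodesic from the vertex of $F$ to that of $E$. Put
\[m^*(E,F)=\sum_jm(B_{j+1},B_j),\]
where $B_0=F$, $B_N=E$, and the other $B_j$ are arbitrary families at the $b_j$.

\begin{lemma}\label{lem!wall}
Let $b_0,\dots,b_{k+1}$ be a chain with $k\ge1$, whose angles are all $\pi$ or all $-\pi$. Let $F$ be a family at $b_0$. There are families $F_k$, $F_{k+1}$ at $b_k$, $b_{k+1}$, with equal phases on the last segment, and a triangle
\begin{align*}
F_k\to F\to F_{k+1},&\qquad m^*(F_j,F)=j/2,&&\text{if the angles are }\pi,\\
F_{k+1}\to F\to F_k,&\qquad m^*(F_j,F)=-j/2,&&\text{if the angles are }-\pi.
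\end{align*}
\end{lemma}

\begin{pf}
By duality, assume that the angles are $\pi$. We may drop the factor $\pi^*M$ from $F=B_0$. By Corollary \ref{cor!families}, choose a fibrewise spherical family $B_1$ at $b_1$ for which $V_1=\uHom(B_1,B_0)$ is a vector bundle. Successive spherical twists give families at the $b_j$, with triangles
\[B_{j+1}\to B_j\otimes V_j\to B_{j-1},\qquad V_{j+1}=\uHom(B_{j+1},B_j)=V_j^\vee.\]
Set $M_0=\Oh$ and $M_1=V_1$, and let $M_{j+1}$ be the cokernel of the natural map $M_{j-1}\to V_{j+1}\otimes M_j$. On each fibre this is the construction of the preprojective Kronecker modules. Since $V_1$ has rank at least $4$ when $b_0$ is a branch point, these maps are fibrewise injective. If $b_0$ is a cusp, then $k=1$ and no cokernel is needed.

The octahedral axiom now gives triangles $B_{j+1}\otimes M_{j-1}\to B_j\otimes M_j\to B_0$. Put $F_k=B_k\otimes M_k$ and $F_{k+1}=B_{k+1}\otimes M_{k-1}[1]$. Their phases agree by Lemma \ref{lem!stab}(2). By induction, the slope of $M_j$ is zero for even $j$, and is that of $V_1$ for odd $j$. This gives the values of $m^*$.
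\end{pf}

\paragraph{Proof of Theorem \ref{thm!straight}}
Let $F$ be a family at $b_0\ne\infty$. Let $b_0,b_1,\dots,\infty$ be the geodesic, with initial direction $\dir$. Define
\[\Xi(F)=m^*(R,F)+\tfrac12\big(\#\text{right turns}-\#\text{left turns}\big).\]
Call a map $F\to G$ with cone $C$ \emph{leading} if $C\preceq_{\dir_0}F$ for some $\dir_0\le\dir$, with $\dir_0<\dir$ if the first turn is a left turn. The identity of $G$ is leading. Call $F$ \emph{terminal} if the geodesic has no turn, or has a single turn of angle $-\pi$. In the second case $b_0$ is a cusp.

Given a leading map with $F$ not terminal, we construct a new leading map $F'\to F\to G$. Choose $k$ maximal such that the turns at $b_1,\dots,b_k$ are all to the same side, and the first $k-1$ have angle $\pm\pi$. Prolong the line $b_0\cdots b_k$ through the angle $\pm\pi$ on that side, up to the next vertex $b'$, and apply Lemma \ref{lem!wall}.

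The points of the segment $b_kb'$ are limits of points visible from $b_0$. Their directions tend to $\dir$ from below for left turns, and from above for right turns. By Lemma \ref{lem!stab}(3) and continuity, $\phi^+(C)\le\phi(F)$ on $b_kb'$. Let $F'$ be the first term of the triangle in Lemma \ref{lem!wall}. The cone $C'$ of $F'\to G$ then satisfies
\begin{equation}\label{eqn!cone}
\phi^+(C')\le\phi(F')\quad\text{on the segment }b_kb'.
\end{equation}

\emph{Left step.} Here $F'$ is at $b_k$, and $\Xi(F')=\Xi(F)$. The new map is leading by \eqref{eqn!cone} and the maximality of $k$.

\emph{Right step.} Here $F'$ is at $b'$. We claim that the new map is leading and that $\Xi(F')>\Xi(F)$. Consider the chain $b',b_k,b_{k+1},\dots,\infty$, whose angle at $b_k$ is some $\alpha\le0$. Let $\Xi'$ be the expression defining $\Xi(F')$, but evaluated along this chain, with $b_k$ counted as a right turn. Lemma \ref{lem!wall} gives $\Xi'=\Xi(F)+1$. There are three cases.

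If $\alpha\le-\pi$, the chain is a geodesic whose first turn is a right turn. So $\Xi(F')=\Xi'$, and the claim follows from \eqref{eqn!cone}.

If $\alpha=0$, then $b'=b_{k+1}$. This vertex is not $\infty$, as $F$ is not terminal, and it is a left turn by maximality. Again $\Xi(F')=\Xi'$. The new initial direction exceeds $\overrightarrow{b'b_k}$ by at least $\pi$, so the map is leading.

If $-\pi<\alpha<0$, let $b''$ be the first common vertex of the geodesics from $b'$ and from $b_k$ to $\infty$. These geodesics and the segment $b'b_k$ bound a polygon. By Gauss--Bonnet it is a pseudo-triangle, with corners $b',b_k,b''$ in anticlockwise order. Its $N$ other vertices are right turns of the old geodesic or left turns of the new one. If $b''\ne\infty$, both geodesics turn to the same side there, because their angles differ by less than $\pi$. Thus Proposition \ref{prop!holonomy} gives
\[\Xi(F')-\Xi'=\sum_jm(B_j,B_{j+1})-\frac{N+1}2>-1.\]
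The new initial direction is greater than $\overrightarrow{b'b_k}$. This proves the claim.

Each step shortens the geodesic, except for a right step with $k=1$ and $\alpha\le-\pi$. That step preserves the length and reduces the absolute value of the first angle by $\pi$. So the process ends with a terminal $F$.

For this $F$, the complex $\uHom(R,F)$ is a shifted vector bundle of slope $\Xi(F)-\frac12$. If there is no turn, this is Corollary \ref{cor!families}(1). If there is one turn, use Lemma \ref{lem!wall}, in which $F_2$ is supported on $\ell_x$.

On the last segment, $F$ is semistable and $\phi^+(C)\le\phi(F)$. Shift $R$ to have the same phase as $F$, so that the bundle lies in degree $1$. The process did not depend on $y$. So we may choose $y$ such that no shift of $\Oh_y$ is a stable factor of $C$ there. Then $\Hom(R,C)=0$ on our fibre, and
\[\mathcal{H}^1\uHom(R,F)\to\mathcal{H}^1\uHom(R,G)\]
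is injective. Hence $\Xi(G)\le\Xi(F)\le c+\frac12$. The first inequality is strict if a right step occurred.

Applying this to the derived duals gives $\Xi(G)\ge c+\frac12$. So no right step occurs for $G$ or for its dual. But left steps only remove left turns, and they lead to branch points. Therefore, if the geodesic has a right turn, then $G$ is terminal. If it has a left turn, then the dual of $G$ is terminal.\hfill$\square$

\section{Proof of Theorem \ref{thm!main}}\label{sec!proof}

\subsection{Straight geodesics which come from the threefold}

\begin{lemma}\label{lem!integral}
For $\mu\in\QQ$, the integral $I(\mu)=\int_0^\infty g(\mu+i\gamma)\,d\gamma$ is greater than $\frac1{16}$.
\end{lemma}

\begin{pf}
By homogeneity, the hole $\beta_0+i\gamma_0$ contributes $\gamma_0\kappa(|\beta_0-\mu|/\gamma_0)$ for a positive bounded function $\kappa$. The equation for $g_z$ gives $(1+u^2)\kappa''=6\kappa$ and $\kappa'(0)=-\frac12$. Hence $\kappa$ is convex, and
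\[\kappa(u)=\tfrac1\pi\big(u^2+\tfrac23-u(1+u^2)\operatorname{arccot}u\big).\]
The two nearest holes of the form $k+i/\sqrt2$ contribute at least $\sqrt2\,\kappa(1/\sqrt2)=0.069\ldots$.
\end{pf}

Now let $X$ be any smooth quartic threefold, and $\Ay$ an admissible subcategory. Let $\rho$ be the rank of $A_x$, which is independent of $x$.

\begin{prop}\label{prop!rank}
Let $\Sig$ be a smooth hyperplane section of Picard rank one. Either $\rho=0$ and $T_\Ay$ is a shift of a power of $L$, or $0<\rho<8$ and $T_\Ay(\Oh_x)$ is a shifted vector bundle on $\Sig-\{x\}$ for each $x\in\Sig$.
\end{prop}

\begin{pf}
On $\Sig$, the twist $T_\Ay$ is a shift of a word $w$. If $w(\infty)=\infty$, we are in the first case, so suppose otherwise. By \cite{BOR}, $\Ay$ extends over an \'etale neighbourhood of $X$ in the space of quartics. The condition that $w^{-1}T_\Ay$ sends skyscrapers to shifted skyscrapers is open. So the same word describes the twist on nearby sections of Picard rank one. Both $\rho$ and the geodesic depend only on $w$ and the shift. To determine them, we may therefore assume that $X$ has algebraically independent coefficients.

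By Corollary \ref{cor!families}(2), $G=T_\Ay(\Oh_{\ell_x})$ is a family at $w(\infty)$. By \eqref{eqn!twist}, it is the cone of $\varphi^*A_x\to\Oh_{\ell_x}$. Since $\varphi$ contracts $\ell_y$, Theorem \ref{thm!straight} applies. So the geodesic lies over a vertical line $\beta=\mu$, and $\rho\ne0$. If it is a segment, $T_\Ay(\Oh_x)$ is a shifted bundle by Lemma \ref{lem!stab}(2). Otherwise it is a shift of the twist, or inverse twist, of $\Oh_x$ in a spherical bundle. These conclusions also hold on the original $\Sig$.

We compute $\omega(\sigma_\infty h_\mu,G)$ in two ways. The vector $v=v(G)=n-v(\varphi^*A_x)$ is isotropic, so $\chi(\varphi^*A_x,\varphi^*A_x)=2\rho$. Equations \eqref{eqn!cusp} and \eqref{eqn!pullback} give the value $1+\rho/6$. On the other hand, \eqref{eqn!cusp} and the equivariance of $\sigma$ give
\[\chi\Big(h_\mu,\int_\infty^{w(\infty)}\theta\,v\Big)-\tfrac1{12}\chi(h_\mu,T_\Ay h_0).\]
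The function $\chi(h_\mu,P(p)v)$ vanishes on $\beta=\mu$, and its $\beta$-derivative there is $4\rho$. So the first term is $4\rho I(\mu)$.

The isometry $-\sgn(\rho)T_\Ay$ preserves $\HH$ and its orientation. It carries a downward vertical line to the upward line $\beta=\mu$. Hence $T_\Ay^{-1}h_\mu=\sgn(\rho)h_{\mu'}$ for some $\mu'$, and the second term is $\frac13\sgn\rho$. We conclude that
\[I(\mu)=\frac1{24}+\frac1{6\rho}\quad\text{if }\rho>0,\qquad I(\mu)=\frac1{24}+\frac1{3\rho}\quad\text{if }\rho<0.\]
Lemma \ref{lem!integral} now gives $0<\rho<8$.
\end{pf}

\subsection{The classification}

Write $N(X)$ for the numerical Grothendieck group. It has rank $4$. Its Euler form is unimodular, as one sees using $\Oh_X$, a hyperplane section, a line and a point. The kernel of $i^*$ on $N(X)$ is spanned by the point class.

\begin{lemma}\label{lem!support}
If $A_x=0$ for some $x\in X$, then $\Ay=0$.
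\end{lemma}

\begin{pf}
We have $A_x=0$ on an open set, and $\rho=0$. So $T_\Ay=L^k$ on a very general $\Sig$. The map $\mathrm{id}\to T_\Ay$ is nonzero at general points, so $k\ge0$.

If $k>0$, then $1-T_\Ay$ has rank two on $\Lambda$, so $N(\Ay)$ has rank at least two. It consists of classes of rank zero, and the point class lies in $N(\Ay^\perp)$. So $\pr[\Oh_\Sig]\equiv[\Oh_\Sig]$ modulo the point class. By \eqref{eqn!twist}, this gives $k=-1$, a contradiction.

So $k=0$, and $\mathrm{id}\to T_\Ay$ is an isomorphism. For $x\in\Sig$ we get $i^*A_x=0$, hence $\Hom(A_x,A_x)=\Hom(A_x,\Oh_x)=0$. Thus the objects of $\Ay$ are supported away from the ample divisor $\Sig$. They have finite support, so $\Ay$ is preserved by the Serre functor. It is therefore a direct factor of $D^b(X)$, and must be zero.
\end{pf}

\paragraph{Proof of Theorem \ref{thm!main}}
The list in the theorem is closed under taking orthogonals, because ${}^\perp\Oh(k)=\Oh(k+1)^\perp$. So we may assume that $\Ay\ne0$ and that $N(\Ay)$ has rank at most two.

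Choose a very general $x\in X$. No line passes through $x$, so every curve on $X$ meets a general hyperplane through $x$ at some point other than $x$. By Proposition \ref{prop!rank}, $A_x$ is therefore a shifted vector bundle of rank $\rho$ outside a finite set.

Suppose that $\rho=0$. Then $A_x$ and $B_x$ have finite supports, which are disjoint by orthogonality and agree away from $x$. So one of these objects vanishes. Lemma \ref{lem!support} gives $\Ay=0$ or $\Ay^\perp=0$, both of which are excluded.

Thus $\rho>0$, and the point class is not in $N(\Ay)$. So $i^*$ is injective on $N(\Ay)$, and its adjoint $\pr i_*$ is rationally surjective. Hence $1-T_\Ay$ has the same rank as $N(\Ay)$, and $T_\Ay$ has a nonzero fixed vector. Now $-T_\Ay$ is an orientation preserving isometry of $\HH$ with eigenvalue $-1$, so it is a half turn. It follows that $N(\Ay)=\ZZ e$, where $e$ has Euler square $\pm1$. Projecting the point class gives $\rho=\pm(\operatorname{rk}e)^2$. The rank of $e$ is odd, since $i^*e\in\Lambda$ has square $\pm2$. As $0<\rho<8$, we conclude that $\rho=1$.

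The complex $Q=R\mathcal{H}om(A_x,B_x)[-1]$ has no hypercohomology, and is isomorphic to $\Oh_X$ outside a finite set. Its cohomology sheaves have no $H^2$ or $H^3$, so the hypercohomology spectral sequence degenerates. Hence each of them is acyclic, and $Q$ is the ideal sheaf of one reduced point.

The derived fibre of $Q$ has total dimension $7$ at that point, and $1$ elsewhere. This dimension is the product of those for $A_x$ and $B_x$. Since $7$ is prime, one of $A_x$, $B_x$ is a shifted line bundle $\Oh_X(k)$ on all of $X$.

If it is $A_x$, then every $A\in\Ay\cap{}^\perp A_x$ satisfies $\Hom^*(A,\Oh_x)=0$. By Lemma \ref{lem!support} this admissible subcategory vanishes, so $\Ay=\Span{\Oh_X(k)}$. If it is $B_x$, the same argument gives $\Ay^\perp=\Span{\Oh_X(k)}$, contrary to the assumption on $N(\Ay)$.\hfill$\square$

\appendix
\section{Appendix: Holes on the tangent lines of a pseudo-triangle}\label{app}

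We keep the notation of the proof of Proposition \ref{prop!holonomy}.

\begin{lemma}\label{lem!estimate}
We have $\sum_bE_b<\frac12+\frac1{2\pi}\sum_b\eps_b$.
\end{lemma}

\begin{pf}
Two points of $\Omega$ are joined inside $\Omega$ by a path of total turning at most $\sum\eps_b<\pi$. Such a path cannot close up in $\HH$, so $\Omega$ embeds in $\HH$.

The lines through $b$ with directions in $[\dir_b,\dir_b+\eps_b]$ are the \emph{tangent lines}. Extend one from its locus of contact until it next meets the boundary. The resulting chord touches all three sides of $\Omega$, because each piece that it cuts off must have three convex angles. Hence any two such chords meet.

On a line containing two holes, the holes are equally spaced, with some \emph{period} $l$. Such a tangent line contributes at most $1/(e^{2l}-1)$ to $\sum E_b$. A line containing edges contributes half of this at each end of its locus of contact.

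Write holes as $(a+b,d,a-b)$, so that $a,b,d$ are integers with $a^2-b^2-2d^2=1$. The distance from $o$ is $\operatorname{arccosh}a$. In particular, distinct holes are at least $l_0=\operatorname{arccosh}2>1.3$ apart. Put $l_1=\operatorname{arccosh}10$, so that $l_1<3$ and $e^{l_1}>19.9$.

\emph{Short periods.} Up to signs and the action of $\Gamma$, the lines of period less than $l_1$ join $o$ to the holes in the following table. A line is cut out by a primitive integral functional $(a^*,b^*,d^*)$. We record its norm $\nu$ for the invariant form $2b^{*2}+d^{*2}-2a^{*2}$.
\[\renewcommand{\arraystretch}{1.2}
\begin{array}{c||c|c|c}
(a,b,d)&(2,1,1)&(3,0,2)&(5,4,2)\\\hline\hline
\nu&3&2&6\\
1/(e^{2l}-1)\le&0.0774&0.0304&0.0104\\
\text{number of tangent lines}\le&2&2&3
\end{array}\]
To obtain the last row, note that two functionals of norm $\nu$ have inner product congruent to $\nu$ modulo $2$. So if the lines cross, the cosine of their angle is at most $1-2/\nu$ in absolute value. For pairwise crossing lines, the consecutive angles have sum at most $\pi$, by the exterior angle inequality. The bounds follow. Short periods therefore contribute less than $\frac14$.

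\emph{Long periods.} Let $t_b\ge l_1$ be the least long period among the tangent lines at a vertex $b$ with $\eps_b>0$. Consider two holes whose distances from $b$ lie in $[t,t+\log2)$. By the cosine rule and the bound $l_0$, they subtend an angle greater than $e^{-t}$ at $b$. So the sector contains at most $1+\eps_be^t$ such holes. Summing over $t=t_b+j\log2$, the long periods at $b$ contribute at most
\[\tfrac43e^{-2t_b}+2e^{-t_b}\eps_b\le\tfrac43e^{-2t_b}+\frac{\eps_b}{2\pi}.\]

Suppose that one side has $k\ge4$ such vertices with $t_b\le t$, not counting its corners. The corresponding chords at the first and last of them meet. Between its locus of contact and the meeting point, each chord contains no hole, so it has length at most $t$. By convexity, the part of the side between them has length at most $2t$. It contains $k-2$ holes, so $k\le3+2t/l_0$. Including the corners, at most $12+5t$ vertices have $t_b\le t$. Therefore
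\[\tfrac43\sum_be^{-2t_b}\le\tfrac43\int_{l_1}^\infty(12+5t)\,2e^{-2t}\,dt=\tfrac43(14.5+5l_1)e^{-2l_1}<0.1.\]
Adding the short and long periods proves the lemma.
\end{pf}

\end{document}
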